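\documentclass[12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage{hyperref}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\CP}{\mathbb{CP}^2}
\newcommand{\CPb}{\overline{\mathbb{CP}^2}}
\newcommand{\RP}{\mathbb{RP}^3}
\newcommand{\SW}{\operatorname{SW}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\B}{\mathcal{B}}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\theoremstyle{definition}
\newtheorem{rmk}{Remark}
\newtheorem{definition}{Definition}[section]

\title[Irreducible 4-manifolds with $c_1^2<0$]{Geography of irreducible 4-manifolds with nontrivial Seiberg--Witten invariants and negative $c_1^2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that a closed $4$--manifold with $b_1=0$ and nontrivial Seiberg--Witten invariants can be irreducible even though $c_1^2=2e+3\sigma$ is negative. There are examples with fundamental group $\Z_2\times\Z_2$ for every odd $b_2^+\geq 3$. With virtually free fundamental groups, we realize every lattice point with odd $b_2^+\geq 3$ and $c_1^2<0$ by infinitely many such smooth structures on a single topological manifold. The construction replaces the neighborhood of a $(-2)$--sphere by a piece of a definite quotient of the $K3$ surface. This changes the basic classes as two blow-ups would, but creates no exceptional sphere. A separate argument shows that every pair $(b_2^+,b_2^-)$ is realized by an irreducible $4$--manifold with $b_1=0$.
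\end{abstract}
\maketitle

\section{Introduction}

This paper is about the outer boundary of the geography of irreducible $4$--manifolds. A closed, oriented, smooth $4$--manifold $X$ is \emph{irreducible} if in every smooth splitting $X=A\#B$ one summand is a homotopy $4$--sphere. Write $c_1^2=2e+3\sigma$, which equals $4+5b_2^+-b_2^-$ when $b_1=0$. Blowing up lowers $c_1^2$ by one and keeps the Seiberg--Witten invariants nontrivial. Our guiding question is whether this is the only way to reach negative values: must a $4$--manifold with $b_1=0$, nontrivial Seiberg--Witten invariants and $c_1^2<0$ be reducible?

For symplectic manifolds with $b_2^+>1$ the answer is yes, by the work of Taubes \cite{Taubes}. The line $c_1^2=0$ has accordingly been the edge of the irreducible geography. Large regions on its nonnegative side were filled by simply--connected manifolds in \cite{ABBKP}. Arabadji and Morgan \cite{AM}, building on \cite{BSS24}, filled all but seven points of the region $\{2e\geq 3|\sigma|,\ b_2^\pm>0\}$ by irreducible manifolds with order two fundamental group. They point out that they know of no irreducible $4$--manifold with $b_1=0$ and $c_1^2<0$. For simply--connected manifolds the existence question is Problem 5 in \cite{Stern}. Recent work has produced smaller examples on the nonnegative side \cite{Baykur,BSS26}, and Baykur, Stipsicz and Szab\'o \cite{BSS26} note that no irreducible example with nontrivial Seiberg--Witten invariants and $c_1^2<0$ is known.

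We show that such examples exist, and that they can have finite fundamental group. Let $H$ be the quotient of the $K3$ surface by the free action of $\Z_2\times \Z_2$ described in Section \ref{sec:H}. Quotients of this kind go back to Hitchin \cite{Hitchin}. The manifold $H$ is negative definite, with $b_2=4$.

\begin{theorem}\label{thm:finite}
Let $m\geq 3$ be odd and let $n\in\{5m+5,\,5m+6\}$. The topological manifold
\[
H\,\#\, m\CP\,\#\,(n-4)\CPb,
\]
which has $\pi_1\cong\Z_2\times\Z_2$ and $c_1^2\in\{-1,-2\}$, admits infinitely many irreducible smooth structures with nontrivial Seiberg--Witten invariants.
\end{theorem}

The smallest case is $H\#3\CP\#16\CPb$. Theorem \ref{thm:finite} is the first step of an iteration that covers the whole negative region.

\begin{theorem}\label{thm:main}
Let $m\geq 3$ be odd and let $n\geq 5m+5$. There is a closed, oriented topological $4$--manifold with $b_1=0$, $b_2^+=m$ and $b_2^-=n$ which admits infinitely many irreducible smooth structures with nontrivial Seiberg--Witten invariants. Its fundamental group is the free product of $\lceil (n-5m-4)/2\rceil$ copies of $\Z_2\times\Z_2$.
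\end{theorem}

When $b_1=0$, Seiberg--Witten invariants can be nonzero only for odd $b_2^+$. So Theorem \ref{thm:main} realizes every lattice point with $b_2^+>1$ and $c_1^2<0$ that could possibly occur. In particular, Taubes's inequality has no analogue for irreducible manifolds with nontrivial invariants: $c_1^2$ is unbounded below for fixed $b_2^+$, and $|\sigma|/e$ comes arbitrarily close to $1$.

If we drop the requirement on Seiberg--Witten invariants and allow larger groups, a softer argument settles the geography problem for $b_1=0$ completely.

\begin{theorem}\label{thm:all}
For every $(m,n)\in\Z_{\geq0}\times\Z_{\geq 0}$ there is an irreducible closed, oriented, smooth $4$--manifold with $b_1=0$, $b_2^+=m$ and $b_2^-=n$.
\end{theorem}

We do not obtain examples with trivial or cyclic fundamental group, and with finite fundamental group we reach only $c_1^2=-1$ and $-2$. See Section \ref{sec:conclusion} for these limitations.

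\subsubsection*{Summary of techniques}
The intersection form of $H$ is diagonal, so gauge theory treats $H$ much like $\#4\CPb$. However, the universal cover of $H$ is spin, so none of the diagonal classes $e_1,\dots,e_4$ is represented by a sphere, even an immersed one. The class $e_1-e_2$, on the other hand, is represented by an embedded sphere. We remove a neighborhood of this sphere from $H$, remove a neighborhood of a $(-2)$--sphere from a minimal symplectic manifold $M$, and glue the two complements along $\RP$. The result has the basic classes of $M\#2\CPb$. In any connected sum splitting, the Seiberg--Witten invariants force the homology of one summand to be spanned by some of the two new classes. The Hopf homomorphism $H_2(X)\to H_2(\pi_1X)$ then rules out each remaining possibility. The new manifold contains another $(-2)$--sphere, so the construction can be repeated.

Several of the ingredients are familiar. Kotschick, Morgan and Taubes \cite{KMT} used connected sums with definite manifolds to produce non-symplectic manifolds with nontrivial invariants. Reading off a definite summand from the basic classes is the method of Kotschick \cite{Kotschick} and Hamilton--Kotschick \cite{HK}. Gluing along $(-2)$--spheres appears in \cite{Stern}, where it is applied to two $K3$ surfaces and kills the Seiberg--Witten invariants. What is new here is the use of a definite manifold whose diagonal classes are not spherical, which keeps the invariants alive while destroying every splitting sphere.

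\subsubsection*{Outline of paper}
Section 2 collects the results we quote. Section 3 constructs $H$, defines the cut-and-paste operation, and proves the irreducibility criterion. Section 4 supplies symplectic building blocks and proves Theorems \ref{thm:finite} and \ref{thm:main}. Section 5 proves Theorem \ref{thm:all}. Section 6 describes what remains open.

\section{Background}

All manifolds are connected and oriented, and homology has integer coefficients. For a closed $4$--manifold $X$ we write $L(X)=H_2(X)/\mathrm{Torsion}$, and we identify this lattice with $H^2(X)/\mathrm{Torsion}$. Throughout,
\[
G=\Z_2\times\Z_2,
\]
$D$ is the disk bundle over $S^2$ with Euler number $-2$, and $Y=\partial D\cong\RP$.

\subsection{Seiberg--Witten invariants}
Let $X$ be closed, with $b_1=0$ and $b_2^+>1$. A spin$^c$ structure $\fs$ has expected dimension
\[
d(\fs)=\tfrac14\big(c_1(\fs)^2-c_1^2(X)\big),
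\]
and $\SW_X(\fs)=0$ if $d(\fs)<0$. We set
\[
\B(X)=\{c_1(\fs)\in L(X):\SW_X(\fs)\neq0\},\qquad \|X\|=\sum_{\fs}|\SW_X(\fs)|.
\]
The set $\B(X)$ of \emph{basic classes} is finite, and $\|X\|$ is a diffeomorphism invariant. We say $X$ has \emph{simple type} if every basic class has square $c_1^2(X)$. If $X=A\#B$ with $b_2^+(A)>0$ and $b_2^+(B)>0$, then $\B(X)$ is empty. We need one gluing result.

\begin{theorem}[{\cite[Theorem 1]{Mich}; see also \cite{KMT,FSrat}}]\label{thm:glue}
Let $X_0=W\cup P_0$ and $X_1=W\cup P_1$ be closed $4$--manifolds with $b_1=0$ and $b_2^+>1$, split along $S^3$ or a lens space. Suppose each $P_i$ is negative definite with $b_1(P_i)=0$. If $\fs_0$ and $\fs_1$ are spin$^c$ structures on $X_0$ and $X_1$ which agree on $W$ and have nonnegative expected dimensions, then $\SW_{X_0}(\fs_0)=\pm\SW_{X_1}(\fs_1)$.
\end{theorem}

This includes the blow-up formula. If $X$ has simple type, then so does $X\#\CPb$, and its basic classes are the classes $K\pm E$ with $K\in\B(X)$.

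\subsection{Symplectic sums and knot surgery}

\begin{theorem}[Taubes \cite{Taubes}; see \cite{Kotschick}]\label{thm:taubes}
Let $(M,\omega)$ be a closed symplectic $4$--manifold with $b_2^+>1$. Then $M$ has simple type and its canonical class $K_\omega$ is a basic class. If $x^2=K_\omega\cdot x=-1$ and $K_\omega-2x$ is a basic class, then $M$ is not minimal.
\end{theorem}

\begin{theorem}[Usher \cite{Usher}]\label{thm:usher}
A symplectic sum along surfaces of positive genus is minimal, provided that neither complement contains a symplectic $(-1)$--sphere and neither surface is a section of an $S^2$--bundle. In particular, a fiber sum of two relatively minimal Lefschetz fibrations of positive genus is minimal.
\end{theorem}

Let $T$ be a square zero torus in a simply--connected manifold $M$ with $b_2^+>1$, and suppose $M-T$ is simply--connected. Knot surgery along $T$ with a knot $J$ yields a simply--connected manifold $M_J$ with the same intersection form. Regarding the invariants as elements of the group ring $\Z[H_2(M)]$, we have
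\begin{equation}\label{eq:knot}
\SW_{M_J}=\SW_M\cdot\Delta_J(t^2),
\end{equation}
where $t$ is the group element $[T]$ \cite{FSknot,FSsix}. If $T$ is symplectic and $J$ is fibered, then $M_J$ is a symplectic sum of $M$ with $S^1\times S^3_0(J)$.

\subsection{Topological preliminaries}
Recall that $H_2(G)\cong\Z_2$. A homomorphism $\phi\colon\pi_1(X)\to G$ is induced by a map $X\to BG$, and so defines
\[
h_\phi\colon H_2(X)\longrightarrow H_2(G)=\Z_2.
\]
This vanishes on spherical classes. If $\phi$ is an isomorphism, Hopf's theorem says that $h_\phi$ is onto and that its kernel consists exactly of the spherical classes.

Homeomorphism types will be identified with the following case of Boyer's classification. His compatibility condition and his secondary obstruction are both vacuous here, because $H_1(\RP)=\Z_2$ has no nontrivial automorphism and $H^1(\RP)=0$.

\begin{theorem}[Boyer \cite{Boyer}]\label{thm:boyer}
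Let $V_0$ and $V_1$ be compact, simply--connected, smooth $4$--manifolds with boundary $\RP$ and isomorphic intersection forms. Then every orientation--preserving diffeomorphism $\partial V_0\to\partial V_1$ extends to a homeomorphism $V_0\to V_1$.
\end{theorem}

\section{Preliminary constructions and computations}

\subsection{The manifold $H$}\label{sec:H}
Consider the following maps of $T^4=\R^4/\Z^4$:
\begin{align*}
\alpha(x)&=(x_1+\tfrac12,\ x_2,\ -x_3+\tfrac12,\ -x_4),\\
\beta(x)&=(x_1+\tfrac12,\ -x_2,\ x_3,\ -x_4+\tfrac12),\\
\alpha\beta(x)&=(x_1,\ -x_2,\ -x_3+\tfrac12,\ x_4+\tfrac12).
\end{align*}
Together with $x\mapsto-x$ they generate a group $\Gamma\cong\Z_2^3$ of orientation--preserving isometries. Each of the six maps $\pm\alpha,\pm\beta,\pm\alpha\beta$ translates one coordinate by $\frac12$, and so has no fixed point. Hence $G=\Gamma/\{\pm1\}$ acts freely on $T^4/\{\pm1\}$.

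The sixteen cone points of $T^4/\{\pm 1\}$ are the points of order at most two, which form a vector space $\Z_2^4$. The group $G$ acts on them by translations, and its four orbits are the cosets of a plane. So $T^4/\Gamma$ has four singular points, each a cone on $\RP$. Let $H$ be obtained by replacing each cone with a copy of $D$. Then $H$ has a free $G$--cover $\widetilde H$, which is the Kummer surface.

\begin{proposition}\label{prop:H}
The manifold $H$ has the following properties.
\begin{enumerate}[(a)]
\item $\pi_1(H)\cong G$, and $L(H)$ has an orthogonal basis $e_1,\dots,e_4$ with $e_i^2=-1$.
\item $H$ contains disjoint $(-2)$--spheres $S_1$ and $S_2$, whose classes in $L(H)$ are $e_1-e_2$ and $e_1+e_2$.
\item The Hopf homomorphism $h\colon H_2(H)\to\Z_2$ is given by $h(y)=y^2 \bmod 2$.
\item The meridian of $S_1$ is null-homotopic in $H-S_1$.
\end{enumerate}
\end{proposition}

\begin{proof}
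The Kummer surface is simply--connected and spin, with $e=24$ and $\sigma=-16$. So $\pi_1(H)\cong G$, $e(H)=6$ and $\sigma(H)=-4$. Thus $L(H)$ is a negative definite unimodular lattice of rank four, and such a lattice is diagonal. This proves (a).

The four copies of $D$ contain four disjoint $(-2)$--spheres. Their classes are mutually orthogonal vectors of the form $\pm e_i\pm e_j$. Two such vectors have equal or disjoint supports, and at most two of them share a support. After renumbering and changing signs, the classes are therefore $e_1\pm e_2$ and $e_3\pm e_4$. This proves (b).

A spherical class lifts to the spin manifold $\widetilde H$, so $w_2(H)$ vanishes on it and its square is even. Hence $\ker h$ is contained in the group of classes with even square. Both are subgroups of index two in $H_2(H)$, so they coincide. This proves (c).

For (d) we work in $\widetilde H$. The complement of all sixteen exceptional spheres has fundamental group $\Z^4\rtimes\{\pm1\}$. The meridians of the sphere over a point $p\in\Z_2^4$ are the reflections $r_{\tilde p}(x)=2\tilde p-x$, where $\tilde p\in\R^4$ lifts $p$. The preimage of $H-S_1$ is obtained by putting back the twelve spheres over three of the four cosets. Let $p$ lie in the fourth coset. The four cosets of a plane in $\Z_2^4$ sum to zero, so $p=p_1+p_2+p_3$ with the $p_i$ in the other three. Then
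\[
r_{\tilde p_1}r_{\tilde p_2}r_{\tilde p_3}=r_{\tilde p_1-\tilde p_2+\tilde p_3}
\]
is a meridian over $p$, and each of the three factors is trivial in the preimage of $H-S_1$.
\end{proof}

Let $Q=H-\nu S_1$. By (d), $\pi_1(Q)\cong G$ and $\pi_1(\partial Q)\to\pi_1(Q)$ is trivial. The oriented boundary of $Q$ is $-Y$. Since $\RP$ admits an orientation--reversing diffeomorphism, we may fix an orientation--preserving identification $\partial Q\cong Y$.

\subsection{The $H$--construction}

\begin{definition}
Let $S$ be a smoothly embedded $(-2)$--sphere in a $4$--manifold $X$, and write $X=W\cup_Y D$ with $D=\nu S$. The \emph{$H$--construction} on $(X,S)$ is the pair $(X',S')$, where
\[
X'=W\cup_Y Q
\]
and $S'$ is the copy of $S_2$ in $Q$.
\end{definition}

\begin{lemma}\label{lem:top}
Let $X$ be closed with $b_1(X)=0$, and let $(X',S')$ be the $H$--construction on $(X,S)$.
\begin{enumerate}[(a)]
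\item $\pi_1(X')\cong\pi_1(X)*G$.
\item There is an orthogonal decomposition
\[
H_2(X')=H_2(X)\oplus\Z E\oplus\Z E'\oplus F,
\]
where $E^2=(E')^2=-1$ and $F$ is finite. Modulo torsion, $[S']=[S]$.
\item Let $y=x+aE+a'E'+u$ with $x\in H_2(X)$ and $u\in F$. If $p\colon\pi_1(X')\to G$ is the projection onto the new factor, then
\[
h_p(y)=x\cdot[S]+a+a' \pmod 2.
\]
If $\phi\colon\pi_1(X')\to G$ is trivial on the new factor, then $h_\phi(y)=h_{\phi|\pi_1(X)}(x)$.
\end{enumerate}
\end{lemma}

\begin{proof}
The map $\pi_1(Y)\to\pi_1(Q)$ is trivial, and the quotient of $\pi_1(W)$ by the normal closure of $\pi_1(Y)$ is $\pi_1(X)$. So (a) follows from the Seifert--Van Kampen theorem.

Let $P$ be either $D$ or $Q$. Since $H_2(Y)=0$, the sequence of the pair $(W\cup P,Y)$ gives
\begin{equation}\label{eq:pairs}
H_2(W\cup P)=\{(w,v)\in H_2(W,Y)\oplus H_2(P,Y):\ \partial w=\partial v\in H_1(Y)=\Z_2\}.
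\end{equation}
The intersection form is the sum of the rational intersection forms of the two pieces.

We have $H_2(D,Y)=\Z\delta$, where $[S]=2\delta$, $\delta^2=-\frac12$ and $\partial\delta\neq0$. To describe $H_2(Q,Y)$, lift the $e_i$ to $H_2(H)$ in such a way that $[S_1]=e_1-e_2$ exactly, and let $F$ be the torsion subgroup of $H_2(H)$. By excision,
\[
H_2(Q,Y)=H_2(H)/\Z[S_1]=\Z\bar e_1\oplus\Z e_3\oplus\Z e_4\oplus F,
\]
where $\bar e_1$ is the common image of $e_1$ and $e_2$. The boundary map is intersection with $S_1$ modulo $2$. So $\partial\bar e_1\neq0$, while $\partial$ vanishes on $e_3$, $e_4$ and $F$. Rationally $\bar e_1=\frac12[S_2]$, which has square $-\frac12$ and is orthogonal to $e_3$ and $e_4$. Comparing the two cases of \eqref{eq:pairs} by means of $\delta\mapsto\bar e_1$ gives (b), with $E=e_3$ and $E'=e_4$.

For (c), choose a classifying map $H\to BG$ which is constant on the simply--connected set $\nu S_1$. Restrict it to $Q$ and extend it by the constant map on $W$. The resulting map $X'\to BG$ induces $p$. Thus $h_p(w,v)=h(\tilde v)$ for any lift $\tilde v\in H_2(H)$ of $v$. If $x=(w,k\delta)$, then $y=(w,\,k\bar e_1+ae_3+a'e_4+u)$, and Proposition \ref{prop:H}(c) gives $h_p(y)=k+a+a'$. Since $x\cdot[S]=-k$, this is the first formula.

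For the second formula, choose a map $X\to BG$ which induces $\phi|_{\pi_1(X)}$ and is constant on $D$. Restrict it to $W$ and extend it by the constant map on $Q$. Both sides of the formula are then the image of $w$.
\end{proof}

Lemma \ref{lem:top} identifies $L(X')$ with $L(X\#2\CPb)$. The next lemma says that this identification also respects the basic classes.

\begin{lemma}\label{lem:sw}
Suppose in addition that $b_2^+(X)>1$. Then $\B(X')=\B(X\#2\CPb)$ and $\|X'\|\geq\|X\|$.
\end{lemma}

\begin{proof}
Put $Q_0=D\#2\CPb$, so that $X\#2\CPb=W\cup Q_0$. Both $Q$ and $Q_0$ are negative definite fillings of $Y$, with $b_1=0$ and $\sigma=-3$. Modulo torsion, their relative second homology groups are identified by $\bar e_1\leftrightarrow\delta$, $e_3\leftrightarrow E$ and $e_4\leftrightarrow E'$.

On either filling, the first Chern class of a spin$^c$ structure is dual, modulo torsion, to a class
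\[
k\delta+aE+a'E',\qquad k\text{ even},\quad a,a'\text{ odd}.
\]
Every such triple $(k,a,a')$ occurs on $Q_0$. It also occurs on $Q$, because every characteristic vector of $L(H)$ comes from a spin$^c$ structure on $H$, which we can restrict.

For a filling of a rational homology sphere, $c_1(\fs)^2-\sigma$ modulo $8$ depends only on the restriction of $\fs$ to the boundary. In our case this quantity is
\[
3-\tfrac12k^2-a^2-(a')^2\equiv
\begin{cases}
\phantom{-}1\pmod 8&\text{if }k\equiv0\pmod4,\\
-1\pmod 8&\text{if }k\equiv2\pmod4.
\end{cases}
\]
Since $Y$ has only two spin$^c$ structures, this quantity distinguishes them. So spin$^c$ structures on $Q$ and on $Q_0$ with the same triple $(k,a,a')$ agree on $Y$.

As $H^1(Y)=0$, a spin$^c$ structure on either closed manifold is the same as a pair of spin$^c$ structures on the two pieces which agree on $Y$. Therefore, for every spin$^c$ structure on one of $X'$ and $X\#2\CPb$, there is a spin$^c$ structure on the other with the same restriction to $W$ and the same triple. The two have the same first Chern class modulo torsion, and hence the same expected dimension. If this dimension is negative, both invariants vanish. Otherwise they agree up to sign by Theorem \ref{thm:glue}. This proves that the basic classes coincide.

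A spin$^c$ structure on $X\#2\CPb$ is determined by its restriction to $W$ and its triple. Hence $\|X'\|\geq\|X\#2\CPb\|\geq\|X\|$.
\end{proof}

\subsection{An irreducibility criterion}
Given a pair $(M,S)$, let $X_j(M,S)$ be the result of performing the $H$--construction $j$ times, each time along the sphere produced by the previous step. We can write
\begin{equation}\label{eq:Qj}
X_j(M,S)=(M-\nu S)\cup_Y Q_j,
\end{equation}
where $Q_1=Q$ and the filling $Q_j$ does not depend on $(M,S)$.

\begin{proposition}\label{prop:irr}
Let $M$ be a closed, simply--connected, minimal symplectic $4$--manifold with $b_2^+>1$, and let $S\subset M$ be a smoothly embedded $(-2)$--sphere. For every $j\geq1$, the manifold $X=X_j(M,S)$ is irreducible. It has $b_1(X)=0$ and
\[
b_2^+(X)=b_2^+(M),\qquad c_1^2(X)=c_1^2(M)-2j,\qquad \|X\|\geq\|M\|>0.
\]
\end{proposition}

\begin{proof}
Applying Lemma \ref{lem:top} repeatedly, we find
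\[
\pi_1(X)=G_1*\dots*G_j,\qquad L(X)=L(M)\oplus\Z E_1\oplus\dots\oplus\Z E_{2j},
\]
where $G_i\cong G$ and $E_k^2=-1$. Let $p_i\colon\pi_1(X)\to G_i$ be the projection. By Lemma \ref{lem:top}(c), the homomorphism $h_i=h_{p_i}$ vanishes on torsion, and
\begin{equation}\label{eq:hopf}
h_i\Big(x+\sum_k a_kE_k\Big)=x\cdot[S]+a_{2i-1}+a_{2i}\pmod2\qquad\text{for }x\in L(M).
\end{equation}
By Lemma \ref{lem:sw}, Theorem \ref{thm:taubes} and the blow-up formula, $X$ has simple type and
\begin{equation}\label{eq:basic}
\B(X)=\Big\{K+\sum_k\epsilon_kE_k:\ K\in\B(M),\ \epsilon_k=\pm1\Big\}.
\end{equation}
The numerical statements follow.

Now suppose $X=A\#B$. Since $\B(X)$ is nonempty, one of the summands has $b_2^+=0$. Say it is $B$. By Donaldson's theorem \cite{Donaldson}, $L(B)$ has an orthogonal basis of vectors of square $-1$. We show in three steps that $B$ is a homotopy sphere.

\smallskip
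\noindent\underline{Step 1. Every vector $f$ of this basis is one of the classes $\pm E_k$.}

Let $\fs$ be a spin$^c$ structure with $\SW_X(\fs)\neq0$, and let $c=c_1(\fs)$. The number $c\cdot f$ is odd. Changing $\fs$ on $B$ alone, we may add an even multiple of $f$ to $c$ and obtain classes $c_\pm$ with $c_\pm\cdot f=\pm1$. They satisfy
\[
c_\pm^2=c^2+(c\cdot f)^2-1\geq c^2.
\]
By Theorem \ref{thm:glue}, applied along the connected sum sphere, both $c_+$ and $c_-$ are basic classes. Since $X$ has simple type, we conclude that
\begin{equation}\label{eq:reflect}
c\cdot f=\pm1\quad\text{and}\quad c+2(c\cdot f)f\in\B(X)\qquad\text{for all }c\in\B(X).
\end{equation}

Write $f=x+\sum a_kE_k$ with $x\in L(M)$. By \eqref{eq:basic} and \eqref{eq:reflect}, we have $K\cdot x-\sum\epsilon_ka_k=\pm1$ for every $K\in\B(M)$ and every choice of signs. This forces $\sum|a_k|\leq1$.

Suppose all $a_k$ vanish. Then $x^2=-1$, and after changing the sign of $f$ we have $K_\omega\cdot x=-1$. By \eqref{eq:reflect}, $K_\omega-2x\in\B(M)$. This contradicts Theorem \ref{thm:taubes}, since $M$ is minimal.

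So, after changing the sign of $f$, we have $f=x+E_k$ for some $k$. Both $K\cdot x+1$ and $K\cdot x-1$ equal $\pm1$, so $K\cdot x=0$ for all $K\in\B(M)$. Applying \eqref{eq:reflect} to a class with $\epsilon_k=-1$ gives $K+2x\in\B(M)$. The finite nonempty set $\B(M)$ is thus carried into itself by translation by $2x$. Hence $x=0$.

\smallskip
\noindent\underline{Step 2. $B$ is simply--connected.}

We have $\pi_1(X)=\pi_1(A)*\pi_1(B)$, and both factors have finite abelianization. By the Kurosh subgroup theorem, each factor is generated by elements conjugate into the groups $G_k$. Also, each finite group $G_k$ is conjugate into $\pi_1(A)$ or into $\pi_1(B)$. No nontrivial element of $\pi_1(A)$ is conjugate to an element of $\pi_1(B)$.

Suppose $\pi_1(B)\neq1$. Then some $G_i$ is conjugate into $\pi_1(B)$, and $\pi_1(A)$ is generated by elements conjugate into the other $G_k$. So $p_i$ is trivial on $\pi_1(A)$, and $h_i$ vanishes on $L(A)$.

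By Step 1, $L(A)=L(B)^\perp$ contains $L(M)$. The class $[S]$ has square $-2$, so it is primitive in the unimodular lattice $L(M)$. Hence there is an $x\in L(M)$ with $x\cdot[S]$ odd. By \eqref{eq:hopf}, $h_i(x)=1$, which is a contradiction.

\smallskip
\noindent\underline{Step 3. $b_2(B)=0$.}

By Step 2, every class in $H_2(B)$ is spherical, so every $h_i$ vanishes on $L(B)$. By \eqref{eq:hopf}, each $E_k$ has $h_i(E_k)=1$ for some $i$. So no $E_k$ lies in $L(B)$, and Step 1 gives $L(B)=0$.

\smallskip
Thus $B$ is simply--connected with $b_2(B)=0$, and so it is a homotopy $4$--sphere.
\end{proof}

\section{Irreducible manifolds with odd $b_2^+$ and $c_1^2<0$}

Each $H$--construction lowers $c_1^2$ by two. So we need symplectic manifolds on the two lines $c_1^2=0$ and $c_1^2=1$.

\subsection{Building blocks}
The manifolds below are fiber sums of the type introduced by Gompf \cite{Gompf}. We give the details because we need to locate a sphere and a torus in them.

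\begin{lemma}\label{lem:blocks}
Let $m\geq3$ be odd and let $c\in\{0,1\}$. There is a simply--connected minimal symplectic manifold $M$ with $b_2^+=m$ and $c_1^2=c$, which contains the following disjoint surfaces:
\begin{enumerate}[(i)]
\item a $(-2)$--sphere $S$;
\item a symplectic torus $T$ of square zero, such that $M-(S\cup T)$ is simply--connected;
\item a torus of square $-1$.
\end{enumerate}
\end{lemma}

\begin{proof}
We first treat $m=3$. Let $\gamma_1,\dots,\gamma_5$ be the standard chain of curves on a genus two surface, and let $t_i$ be the Dehn twist about $\gamma_i$. The manifold $P=\CP\#13\CPb$ has a genus two Lefschetz fibration with positive factorization
\[
(t_1t_2t_3t_4t_5^2t_4t_3t_2t_1)^2,
\]
see \cite[Chapter 8]{GS}. The manifold $Z_c=(T^2\times S^2)\#(4-c)\CPb$ also has a relatively minimal genus two Lefschetz fibration over $S^2$, with both separating and nonseparating vanishing cycles. For $c=0$ this is due to Matsumoto \cite{Matsumoto}, and for $c=1$ see \cite[Theorem 7]{BK}.

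Let $M$ be the fiber sum of $P$ and $Z_c$, with the fibers identified so that one of the vanishing cycles of $Z_c$ is $\gamma_1$. Then $M$ is symplectic, and it is minimal by Theorem \ref{thm:usher}. The curves $\gamma_i$ normally generate the fundamental group of the fiber, and the fundamental group of each half of $M$ is generated by that of the fiber. So $M$ is simply--connected. We have
\[
e(M)=16+(4-c)+4=24-c,\qquad \sigma(M)=-12-(4-c)=-16+c.
\]
Hence $b_2^+(M)=3$ and $c_1^2(M)=c$. A component of a reducible fiber of $Z_c$ gives the torus in (iii).

Place the reference fiber in the $P$ half. Two Lefschetz thimbles with the same vanishing cycle fit together to form a $(-2)$--sphere. Let $S$ be the sphere formed by the $5$th and $15$th letters of the factorization, both of which are $t_5$. Let $S^*$ be the sphere formed by the $4$th and $7$th letters, both of which are $t_4$. These two pairs are interlaced, so the corresponding arcs in the base cross at the reference point. Thus $S^*$ meets $S$ transversely in the single point $\gamma_4\cap\gamma_5$.

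Let $\lambda$ be the circle in the base over which the two halves are glued, and let $T=\lambda\times\gamma_2$. This is a Lagrangian torus disjoint from $S$ and $S^*$. Let $T^*$ be the sphere formed by the thimble of the first letter $t_1$ and a thimble in $Z_c$ with vanishing cycle $\gamma_1$. It meets $T$ transversely in one point. It is disjoint from $S$, because $\gamma_1\cap\gamma_5=\emptyset$. The spheres $S^*$ and $T^*$ show that both meridians are trivial in $M-(S\cup T)$, so this complement is simply--connected. Since $T$ is homologically essential, it becomes symplectic after a perturbation of the symplectic form \cite[Lemma 1.6]{Gompf}.

For $m=3+2k$ with $k\geq1$, take the symplectic sum of this manifold with the elliptic surface $E(k)$, along $T$ and a regular fiber. This raises $b_2^+$ by $2k$ and leaves $c_1^2$ unchanged. The result is minimal by Theorem \ref{thm:usher}. Let the new $T$ be another regular fiber of $E(k)$. The complement of one fiber in $E(k)$ is simply--connected, and a section shows that the meridian of the new $T$ is conjugate to a meridian of the old one. So (ii) continues to hold.
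\end{proof}

\subsection{Proof of Theorems \ref{thm:finite} and \ref{thm:main}}
Fix an odd $m\geq3$ and an $n\geq5m+5$. There are unique $j\geq1$ and $c\in\{0,1\}$ with
\[
n=5m+4-c+2j,
\]
and $j=\lceil(n-5m-4)/2\rceil$. Let $(M,S,T)$ be as in Lemma \ref{lem:blocks}. For $g\geq1$, let $M_g$ be obtained by knot surgery along $T$ with the connected sum of $g$ trefoils. This knot is fibered, so $M_g$ is symplectic, and it is minimal by Theorem \ref{thm:usher}. The sphere $S$ and the $(-1)$--torus survive in $M_g$. The fundamental group of $S^1\times(\text{knot exterior})$ is normally generated by the boundary, so $M_g-\nu S$ is simply--connected. Define
\[
X^g=X_j(M_g,S).
\]

\noindent\underline{Irreducibility.} By Proposition \ref{prop:irr}, each $X^g$ is irreducible and has nontrivial Seiberg--Witten invariants. It has $b_1=0$, $b_2^+=m$ and $c_1^2=c-2j$, so $b_2^-=n$. Its fundamental group is the free product of $j$ copies of $G$.

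\smallskip
\noindent\underline{Homeomorphism type.} The lattice $L(M_g)$ is odd, with $b_2^+=m$ and $b_2^-=5m+4-c$. The class $[S]$ is primitive. It is not characteristic, because it is orthogonal to a class of square $-1$. By Wall's theorem \cite{Wall}, the isometry group of a unimodular lattice with $b^\pm\geq2$ acts transitively on the primitive non-characteristic vectors of a given square. So $[S]$ is equivalent to the difference of two negative vectors of a diagonal basis. Therefore $M_g-\nu S$ has the same intersection form as
\[
D\,\#\,m\CP\,\#\,(5m+2-c)\CPb.
\]
By Theorem \ref{thm:boyer}, these two manifolds are homeomorphic, and we may prescribe the homeomorphism on the boundary. Gluing $Q_j$ to both, as in \eqref{eq:Qj}, shows that every $X^g$ is homeomorphic to
\[
H_j\,\#\,m\CP\,\#\,(5m+2-c)\CPb,\qquad\text{where }H_j=D\cup Q_j.
\]
Here we choose the gluing of $D$ so that $H_1=D\cup Q=H$. When $j=1$ we have $5m+2-c=n-4$, which gives the manifold of Theorem \ref{thm:finite}.

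\smallskip
\noindent\underline{Infinitely many diffeomorphism types.} By \eqref{eq:knot},
\[
\SW_{M_g}=\SW_M\cdot(t^2-1+t^{-2})^g.
\]
The unitary characters $\chi$ of $H_2(M)$ with $|\chi(t^2-1+t^{-2})|>1$ form a nonempty open subset of a torus. The nonzero Laurent polynomial $\SW_M$ cannot vanish on all of this set. Choosing $\chi$ in it with $\chi(\SW_M)\neq0$, we get
\[
\|X^g\|\geq\|M_g\|\geq|\chi(\SW_M)|\cdot|\chi(t^2-1+t^{-2})|^g.
\]
The right side tends to infinity with $g$. So the manifolds $X^g$ represent infinitely many diffeomorphism types. This completes the proof of both theorems. \qed

\begin{rmk}
The topological manifolds above split off copies of $\CPb$, and their standard smooth structures do as well. So the irreducibility of $X^g$ is a smooth phenomenon. There are many spherical classes of square $-1$ in $X^g$, and the Seiberg--Witten invariants are needed to exclude them. The only classes which these invariants allow are the $\pm E_k$, and they are not spherical.
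\end{rmk}

\section{The remaining lattice points}

The manifolds constructed so far have odd $b_2^+\geq3$. To reach every pair $(m,n)$, including the definite ones, we use a homotopy-theoretic argument. It is in the spirit of Livingston's theorem that every closed $3$--manifold is homology cobordant to an irreducible one \cite{Livingston}.

\begin{proof}[Proof of Theorem \ref{thm:all}]
For $m=n=0$ take $S^4$. Otherwise put $k=m+n$, and let $P$ be a fake projective plane \cite{Mumford}. This is a compact quotient of the complex ball, so it is aspherical, and it has the Betti numbers of $\CP$. Let
\[
Z=mP\,\#\,n\overline P,\qquad \pi_1(Z)=\Gamma_1*\dots*\Gamma_k.
\]
Choose nontrivial elements $g_i\in\Gamma_i$, and disjoint embedded loops $\ell_1,\dots,\ell_{k-1}$ with $\ell_i$ representing $g_ig_{i+1}$.

Let $N\subset S^4$ be the exterior of the spun trefoil. It has the homology of $S^1\times B^3$, its boundary is $S^1\times S^2$, and its fundamental group is the trefoil group. Form $X$ by replacing a neighborhood $S^1\times B^3$ of each $\ell_i$ with a copy of $N$. The identity map of the boundary extends to a map $N\to S^1\times B^3$ which is an isomorphism on homology. These maps assemble to a degree one map $X\to Z$ which is an isomorphism on homology. Hence $b_1(X)=0$, $b_2^+(X)=m$ and $b_2^-(X)=n$.

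Collapsing the connected sum necks gives a map from $Z$ to a wedge of $k$ copies of $P$. This wedge is aspherical, and the composite map from $X$ is an isomorphism on $H_2$. So $H_2(X)$ contains no nonzero spherical class.

We claim that $\pi_1(X)$ is not a nontrivial free product. This group is obtained from $\pi_1(Z)$ by amalgamating trefoil groups $\Lambda_1,\dots,\Lambda_{k-1}$, where the meridian of $\Lambda_i$ is identified with $g_ig_{i+1}$. Both of these elements have infinite order, so all the $\Gamma_i$ and $\Lambda_i$ embed in $\pi_1(X)$.

Given a free splitting of $\pi_1(X)$, consider its Bass--Serre tree, on which each nontrivial element fixes at most one vertex. Each $\Gamma_i$ is the fundamental group of a closed aspherical $4$--manifold, and each $\Lambda_i$ has nontrivial center. So these groups are freely indecomposable. They are not cyclic, so each of them fixes a unique vertex. Let $v_i$ be the vertex fixed by $\Gamma_i$. The elements $g_i$, $g_{i+1}$ and $g_ig_{i+1}\in\Lambda_i$ all have fixed points, so they have a common one \cite[I.6.5]{Serre}. Hence $v_i=v_{i+1}$, and this vertex is also the one fixed by $\Lambda_i$. Thus all of $\pi_1(X)$ fixes a vertex, and the splitting is trivial.

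Finally, suppose $X=A\#B$. By the claim, one summand is simply--connected. Its second homology consists of spherical classes, and so it vanishes. This summand is therefore a homotopy $4$--sphere.
\end{proof}

\section{Conclusion}\label{sec:conclusion}

For irreducible $4$--manifolds with $b_1=0$ there is no restriction on $(b_2^+,b_2^-)$. Among those with $b_2^+>1$ and nontrivial Seiberg--Witten invariants, the only restriction in the region $c_1^2<0$ is that $b_2^+$ be odd. The first two lines of that region are realized with fundamental group of order four. We end with two questions that our method leaves open.

\begin{rmk}
Step 3 of Proposition \ref{prop:irr} relies on $H_2(G)\neq0$. For a cyclic group, the second homology of the group vanishes and every class is spherical. So the argument does not apply to the manifolds with order two fundamental group in \cite{AM}, or to simply--connected manifolds. We do not know whether these homeomorphism types carry irreducible smooth structures with nontrivial Seiberg--Witten invariants when $b_2^+>1$ and $c_1^2<0$.
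\end{rmk}

\begin{rmk}
Each $H$--construction adds a free factor to the fundamental group, and this is why Theorem \ref{thm:finite} stops at $c_1^2=-2$. We do not know whether $c_1^2$ is unbounded below among irreducible manifolds with finite fundamental group, $b_2^+>1$, and nontrivial Seiberg--Witten invariants.
\end{rmk}

\end{document}
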